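# The spectral gap of the 2-D stochastic Ising model with weak boundary fields: a sharp dynamical transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stochastic Ising model in an $l\times l$ square below the critical temperature, with constant boundary condition $\delta\in(0,1]$. We locate the dynamical transition anticipated by Alexander and Yoshida: the spectral gap is exponentially small for $\delta<\delta_c(\beta)$ and at least polynomial for $\delta>\delta_c(\beta)$, where $\delta_c$ is explicit. We also show that one plus side is enough for a polynomial gap, and that the gap with free boundary is $e^{-\tau l}$ up to polynomial factors. For boundary conditions that increase from minus to plus across the square, the gap is at least $cl^{-3}$ at every temperature, and at least $l^{-23/8-o(1)}$ at the critical point. Finally, in every dimension and for every boundary condition, the best trap determines the gap up to a factor of the volume.

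## 1 Introduction

### 1.1 General background and heuristics

Below the critical temperature, the boundary condition decides whether Glauber dynamics in a square of side $l$ is slow or fast.

With free boundary it is slow. The gap is $e^{-\tau l+o(l)}$, where $\tau$ is the surface tension [Tho89, Mar94, CGMS96]. Alexander and Yoshida [AY01], extending [HY97], proved exponential slowness for $\beta\ge\beta_0(\delta)$ whenever the boundary spins average to at most $\delta<1$ in absolute value over each interval of length $l$. See also [Al01].

With plus boundary it is fast. Martinelli [Mar94] proved the lower bound $\exp(-Cl^{1/2+\epsilon})$ at low temperature, and did so also for one plus side and three free sides. The bound for plus boundary was improved in [MT10, LMST13]. Recently Ganguly and Gheissari [GG26] obtained a polynomial bound, with an unspecified exponent, for plus and diagonal Dobrushin boundary conditions at all subcritical temperatures. At the critical point a polynomial bound, again with an unspecified exponent, is due to Lubetzky and Sly [LS12].

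The explanation of slowness given in [AY01] is that the unfavoured phase sticks to the boundary. The authors expected the sticking to cease at higher subcritical temperatures, where the droplet can leave the corners at no cost, and they left this regime open. For a constant boundary condition $\delta$ their picture can be made quantitative. An interface lying along a wall costs $\tau_\delta$ per unit length. Cutting a corner diagonally replaces two wall segments of length $a$, of total cost $2a\tau_\delta$, by a chord of cost $2a\theta$. The trap should therefore disappear exactly when $\tau_\delta>\theta$. The equation $\tau_\delta=\theta$ is the corner-filling line of equilibrium wetting theory [AM02]. We prove that this is the threshold, and that the dynamics is polynomially fast beyond it.

Our lower bounds rest on two observations.

First, the slowest eigenfunction is increasing. Its $L^1$ gradient is therefore at most the volume times the gap, and this remains true after any pinning of spins to one sign.

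Second, the planar Ising measure is invariant under an irreversible dynamics with a preferred direction. This was discovered by Künsch [Ku84]; see also [GB09]. We use a version of this invariance as an exact balance of forces. It bounds the response to pinning a spin near the boundary by the $L^1$ gradient.

We then change the domain one site at a time. This last device is borrowed from the censoring schemes of [PW13, GG26].

### 1.2 Basic definitions

*The lattice and the Gibbs states.* Let $\Lambda=\Lambda(l)=\{1,\dots,l\}^2$, and let $\partial\Lambda$ be its exterior boundary. A boundary condition is an element $\omega\in[-1,1]^{\partial\Lambda}$. The Gibbs state on $\{-1,1\}^\Lambda$ is
$$\mu^\omega(\sigma)=\frac1{Z^\omega}\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda,\ y\in\partial\Lambda,\ x\sim y}\sigma_x\omega_y\Big).$$
Put $s=\sinh2\beta$, so that $\beta>\beta_c$ means $s>1$. For $\beta>\beta_c$ set
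$$\tau=2\beta+\log\tanh\beta,\qquad\theta=\log s .$$
These are the surface tensions per unit $\ell^1$-length in the axis and diagonal directions, and $0<\theta<\tau$.

*The dynamics.* As in [AY01], the flip rates satisfy detailed balance for $\mu^\omega$ and lie between two positive constants. We write $\mathrm{gap}(l,\omega)$ for the smallest positive eigenvalue of minus the generator.

Constants $c,C>0$ may change from line to line. They depend only on $\beta$, on the bounds for the rates and, where it appears, on $\delta$. We take $l\ge2$ in the statements and $l$ large in the proofs.

### 1.3 Statement of main results

For $\beta>\beta_c$ define $\delta_c=\delta_c(\beta)\in(0,1)$ by
$$\cosh(2\beta\delta_c)=\cosh2\beta-e^{-2\beta}\sinh^22\beta .$$

**Theorem 1.1.** *Let $\beta>\beta_c$ and $0<\delta\le1$.*

*(a) If $\delta>\delta_c$, then $\mathrm{gap}(l,\omega)\ge l^{-C}$ for every $\omega\ge\delta$.*

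*(b) If $\delta<\delta_c$ and $\omega\equiv\delta$, then $\mathrm{gap}(l,\omega)\le Ce^{-cl}$.*

We have $\delta_c\to0$ as $\beta\downarrow\beta_c$ and $\delta_c\to1$ as $\beta\to\infty$. Each fixed $\delta\in(0,1)$ therefore shows both behaviours below the critical temperature. The case $\delta=1$ is the theorem of [GG26], which we do not use.

The next result brings two further bounds quoted in [AY01] to polynomial precision.

**Theorem 1.2.** *Let $\beta>\beta_c$.*

*(a) If $\omega\ge0$ and $\omega=1$ on one side of the square, then $\mathrm{gap}(l,\omega)\ge l^{-C}$.*

*(b) For the free boundary condition, $l^{-C}e^{-\tau l}\le\mathrm{gap}(l,0)\le l^{C}e^{-\tau l}$.*

For the following class the exponent is explicit and the temperature is arbitrary. The class contains Dobrushin boundary conditions, and also opposite signs on two sides with the other two sides free.

**Theorem 1.3.** *Let $\omega=-1$ on the left side and $\omega=1$ on the right side. Suppose that $\omega$ is nondecreasing from left to right along the top and along the bottom. Then $\mathrm{gap}(l,\omega)\ge cl^{-3}$ for every $\beta>0$. At $\beta=\beta_c$,*
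$$\mathrm{gap}(l,\omega)\ge c\,l^{-23/8}(\log l)^{-1/2}.$$

The upper bound of [AY01] comes from a single event, the trap. Our last result says that this method never loses more than the volume. Define
$$\Phi=\min_\Gamma\ \frac1{\mu^\omega(\Gamma)\mu^\omega(\Gamma^c)}\sum_{x\in\Lambda}\ \sum_{\sigma\in\Gamma:\ \sigma^x\notin\Gamma}\mu^\omega(\sigma),\tag{1.1}$$
where $\Gamma$ ranges over the nontrivial increasing events and $\sigma^x$ is $\sigma$ flipped at $x$.

**Theorem 1.4.** *For every $d$, every finite $\Lambda\subset\mathbb Z^d$, every $\beta$ and every $\omega$, the gap lies between $c\,\Phi/|\Lambda|$ and $C\Phi$. The constants may also depend on $d$.*

Cheeger's inequality [LS88] gives a lower bound that is quadratic in the bottleneck ratio. The proof of Theorem 1.4 is short and may have been noticed before, but we know of no reference.

We do not treat $\delta=\delta_c$ or general sign-changing boundary conditions, and we do not identify the exponents $C$ in Theorems 1.1 and 1.2.

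## 2 Preliminaries for the proofs

### 2.1 Reductions

All admissible rates have comparable Dirichlet forms. We may thus use the heat-bath generator
$$Ag=\sum_x\big[\mu^\omega(g\mid\sigma_y,\,y\ne x)-g\big].$$
Let $\lambda$ be its gap, and let $M=\sum_x\sigma_x$.

There is an increasing function $f$ with $Af=-\lambda f$ and $\|f\|_\infty=1$; see [Na03]. Indeed, some small perturbation $g$ of $M$ is increasing and has a nonzero projection on the eigenspace. That projection is the limit of the increasing functions $e^{\lambda t}e^{tA}(g-\mu^\omega(g))$. Since $\mu^\omega(f)=0$,
$$f(+)-f(-)\ge1,\tag{2.1}$$
where $\pm$ denote the two constant configurations. The letter $f$ always refers to this eigenfunction.

A *state* $\pi$ is a Gibbs state for some boundary condition, conditioned on some sites of $\Lambda$ being *pinned* to given spins. Pinned sites and boundary sites are called *fixed*. Every state satisfies the FKG inequality and is increasing in its fixed values. Write $\nabla_xg$ for the value of $g$ with $\sigma_x=1$ minus its value with $\sigma_x=-1$, and put
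$$G_\pi(g)=\sum_{x\text{ unpinned}}\pi(|\nabla_xg|).$$
Call $\pi$ *lower* if all its pins are $-1$ and its boundary condition is at most $\omega$. Define *upper* symmetrically.

**Lemma 2.1.** *If $\pi$ is lower or upper, then $G_\pi(f)\le C|\Lambda|\lambda$. If moreover $\beta=\beta_c$, then $G_\pi(f)\le C(\lambda l^{15/8}\sqrt{\log l}+l^{-2})$.*

*Proof.* Let $\pi$ be lower, and let $A_\pi$ be the heat-bath generator on its unpinned sites. A site pinned at $-1$ contributes a nonnegative term to $Af$, and lowering the boundary condition lowers the other terms. Hence $u=A_\pi f\le Af\le\lambda$ on the support of $\pi$. As $\pi(u)=0$, we get $\pi(|u|)\le2\lambda$. Since $f$ is increasing, the Dirichlet form of $f$ and $M$ is at least $cG_\pi(f)$. Thus
$$cG_\pi(f)\le-\pi\big(u\,(M-\pi(M))\big)\le4|\Lambda|\lambda .$$

By [DSS23], a covariance $\mathrm{Cov}(\sigma_x,\sigma_y)$ in an arbitrary external field is at most the zero-field two-point function. At $\beta_c$ the latter is at most $C(1+|x-y|)^{-1/4}$ [MW73]. So the second derivative of $a\mapsto\log\pi(e^{aM})$ is at most $\chi=Cl^{15/4}$. For $t=\sqrt{12\chi\log l}$ this gives $\pi(|M-\pi(M)|>t)\le2l^{-6}$. Since $|u|\le2l^2$, the middle term of the last display is at most $2\lambda t+8l^{-2}$. Upper states are symmetric. ∎

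*Proof of Theorem 1.4.* The upper bound is the variational principle applied to $1_\Gamma$. Let $\mu=\mu^\omega$ and let $g$ be increasing. Integrating over the level sets of $g$,
$$G_\mu(g)\ \ge\ \Phi\int\mu(g>a)\,\mu(g\le a)\,da\ \ge\ \tfrac12\Phi\,\mu(|g-\mu(g)|).\tag{2.2}$$
On the other hand, $cG_\mu(f)\le-\mu(MAf)=\lambda\mu(Mf)\le\lambda|\Lambda|\,\mu(|f|)$. Take $g=f$ in (2.2). ∎

We record three elementary facts. Let $g$ be increasing and let $x$ be unpinned.

* Pinning $x$, or changing a boundary value next to $x$, only reweights the two values of $\sigma_x$. It therefore changes $\pi(g)$ by at most $C\,\mathrm{Cov}_\pi(g,\sigma_x)$.

* If $\phi$ depends only on a set $Y$ of unpinned sites, then $\|\phi\|_\infty\sum_{y\in Y}\sigma_y\pm\phi$ is increasing. By FKG,
$$|\mathrm{Cov}_\pi(g,\phi)|\le\|\phi\|_\infty\sum_{y\in Y}\mathrm{Cov}_\pi(g,\sigma_y).\tag{2.3}$$

* If a set $B$ of unpinned sites has at most $2r$ sites in each row, then
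$$\pi\big(|g-\pi(g\mid\sigma_{B^c})|\big)\le e^{Cr}G_\pi(g).\tag{2.4}$$
To see this, transform one configuration on $B$ into an independent one, site by site and row by row. At most $2r+1$ bonds of $B$ join the earlier sites to the later ones. The product of the weights of the two complementary hybrids is therefore within a factor $e^{Cr}$ of the original product. Sum over the complementary hybrid.

### 2.2 Contours

Here $\beta>\beta_c$. Give the sign $+$ to boundary values equal to $0$. The dual edges that separate opposite signs form a set whose odd vertices are the sign changes along the boundary. A dual edge has weight $e^{-2\beta}$, or $e^{-2\beta|\omega_y|}$ if it borders the boundary site $y$. We split the set into contours in such a way that equal spins at $x$ and $x+(1,1)$ are not separated. The corresponding adjacency of sites is called *triangular*.

For a weighted dual graph $H$, let $Z_O(H)$ be the total weight of the edge sets whose set of odd vertices is $O$. Put $\langle u,v\rangle_H=Z_{\{u,v\}}(H)/Z_\emptyset(H)$. This is a two-point function of the dual Ising model, so Griffiths' inequalities apply. We use the following known facts.

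**(A)** [MW73, PV99] In the plane, with all weights $e^{-2\beta}$,
$$\langle u,v\rangle\le\exp\big(-\max\{\tau\|u-v\|_\infty,\ \theta\|u-v\|_1\}\big),\qquad\langle0,(n,-n)\rangle\ge cn^{-1/2}e^{-2\theta n}.$$
For two points at distance $n$ on the boundary of a half-plane, $\langle u,v\rangle\ge cn^{-3/2}e^{-\tau n}$.

**(B)** [Ab80, PV99] Give the boundary edges of the half-plane the weight $e^{-2\beta\delta}$. For boundary points at distance $n$ we then have $\langle u,v\rangle=e^{-\tau_\delta n+o(n)}$ and $\langle u,v\rangle\le e^{-\tau_\delta n}$, with $0<\tau_\delta\le\tau$. Put $w=e^{2\beta}(\cosh2\beta-\cosh2\beta\delta)/s$. If $w\le1$ then $\tau_\delta=\tau$. Otherwise
$$\cosh\tau_\delta=s+s^{-1}-\tfrac12(w+w^{-1}).$$
Consequently $\tau_\delta-\theta$ has the sign of $s-w$, which is the sign of $\delta-\delta_c$.

**(C)** The random-line representation [PV99], together with $Z_O\le Z_\emptyset$, gives the following bound. Let $H_1,\dots,H_m$ be subgraphs of $H$. Consider the edge sets with odd set $O$ whose contours contain, for $i\le m$, edge-disjoint arcs from $u_i$ to $v_i$ inside $H_i$. Their total weight is at most
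$$C^mZ_\emptyset(H)\prod_{i\le m}\langle u_i,v_i\rangle_{H_i}.$$

**(D)** [CM04] Under the FK measure with free boundary on an $m\times3m$ rectangle, the rectangle has an open lengthwise crossing with probability at least $1-Ce^{-cm}$.

### 2.3 Outline of the proofs

By (2.1), it suffices to pass from $f(-)$ to $f(+)$ through a sequence of states in which the mean of $f$ increases very little. Each step is controlled by one of two lemmas.

Call a state *sorted* if its boundary values are nondecreasing from left to right along the top and along the bottom. A site $x\in\Lambda$ is *irregular* in any of these cases:

* $x$ is unpinned and its left neighbour is a boundary site with value other than $-1$, or its right neighbour is a boundary site with value other than $+1$;
* $x$ is pinned at $+1$ and its right neighbour is a site of $\Lambda$ that is not pinned at $+1$;
* $x$ is pinned at $-1$ and its left neighbour is a site of $\Lambda$ that is not pinned at $-1$.

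Let $X$ be the set of unpinned sites that are irregular or adjacent to an irregular site.

An unpinned site is *exposed* if its left neighbour is fixed at $-1$ or its right neighbour is fixed at $+1$. An unpinned site $(k,1)$ with $k<l$ is also called exposed if the boundary value is $-1$ at $(k,0)$ and nonnegative at $(k+1,0)$.

**Lemma 2.2 (force balance).** *Let $\beta>0$. For a sorted state $\pi$ and an increasing function $g$,*
$$\sum_{x\text{ exposed}}\mathrm{Cov}_\pi(g,\sigma_x)\le CG_\pi(g)+C\sum_{x\in X}\mathrm{Cov}_\pi(g,\sigma_x).$$

Below the critical temperature, the last sum is small when $X$ lies in the plus phase. Let $r=\lceil K\log l\rceil$, where $K$ is a large constant, and let $B(x)=\{y\in\Lambda:\|y-x\|_\infty<r\}$. Let $\mathcal M$ be the set of sites of $\Lambda$ that are joined to a fixed value $-1$ by a nearest-neighbour path of minus spins.

**Lemma 2.3 (screening).** *Let $\beta>\beta_c$ and let $K$ be large. Let $\pi$ be a state whose fixed values lie in $\{-1\}\cup[0,1]$ and equal $1$ on $r$ consecutive sites of one side of $\partial\Lambda$. For unpinned $x$, put $\varepsilon_x=l^{-10}+2\pi(x\in\mathcal M)$. Then*
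$$\pi(\sigma_x\mid\text{all unpinned spins outside }B(x)\text{ are }+1)-\pi(\sigma_x)\le\varepsilon_x,\tag{2.5}$$
*and for increasing $g$ with $|g|\le1$,*
$$\mathrm{Cov}_\pi(g,\sigma_x)\le l^CG_\pi(g)+2\varepsilon_x.\tag{2.6}$$

The third lemma locates $\mathcal M$. By the *spike in row $j$* we mean the sites $(1,j),\dots,(r,j)$, pinned at $+1$.

**Lemma 2.4.** *Let $\beta>\beta_c$ and let $K$ be large. Each of the following events has probability at most $l^{-10}$.*

*(a) For $1\le k<l$, take the boundary values $+1$ on the right side, $-1$ on the rows $1,\dots,k$ of the left side, and $0$ elsewhere. Add the spike in row $k+1$. The event is that $\mathcal M$ contains a site $(i,j)$ with $i\ge r-1$ and $j\ge k-1$.*

*(b) Let $\delta>\delta_c$ and $1\le k\le n\le l$. On $\Lambda(n)$, take the boundary values $-1$ on the first $k$ sites of the left side and of the bottom, and $\delta$ elsewhere. The event is that $\mathcal M$ contains a site $(i,j)$ with $i\ge r-2,\ j\ge k-2$, or with $i\ge k-2,\ j\ge r-2$.*

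Theorem 1.3 needs only Lemmas 2.1 and 2.2.

*Proof of Theorem 1.3.* Start from $\mu^\omega$. At each step choose a row uniformly at random, and pin its rightmost unpinned site, if there is one, to $+1$. All states that occur are upper and sorted, and they have no irregular sites. The site chosen is exposed. By Lemma 2.2, the expected increase of $\pi(f)$ in one step is at most $Cl^{-1}G_\pi(f)$.

Each row has to be chosen $l$ times, so the expected number of steps is at most $Cl^2$. Hence
$$f(+)-\mu^\omega(f)\le Cl\max_\pi G_\pi(f).$$
Pinning to $-1$ from the left gives, in the same way,
$$\mu^\omega(f)-f(-)\le Cl\max_\pi G_\pi(f),\tag{2.7}$$
where the maximum is now over lower states. Combine these bounds with (2.1) and Lemma 2.1. ∎

## 3 Proof of Lemmas 2.2, 2.3 and 2.4

### 3.1 Proof of Lemma 2.2

For $x\in\Lambda$, let $E,W,N,S$ be the values at its right, left, upper and lower neighbours. Define
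$$w_x=\big(e^{-2\beta\sigma_xW}-e^{-2\beta\sigma_xE}\big)\psi_x,\qquad\psi_x=e^{-2\beta\sigma_xN}+e^{-2\beta\sigma_xS}.$$

*Step 1: $w_x$ has conditional mean zero.* We have
$$e^{\beta\sigma_x(E+W+N+S)}\,w_x=4\sigma_x\sinh\big(\beta(E-W)\big)\cosh\big(\beta(N-S)\big),$$
which is odd in $\sigma_x$. So, for unpinned $x$, the mean of $w_x$ given the other spins is zero. Therefore
$$\mathrm{Cov}_\pi\Big(g,\sum_{x\text{ unpinned}}w_x\Big)\le CG_\pi(g).\tag{3.1}$$

*Step 2: the sum over $\Lambda$ telescopes.* Let $w'_x$ be defined like $w_x$, but with all left boundary values replaced by $-1$ and all right boundary values by $+1$. Then $E,W\in\{-1,1\}$, and
$$w'_x=s(E-W)\sigma_x\psi_x=s(E-W)\sum_{y\in\{N,S\}}\big(\sigma_x\cosh2\beta y-\sinh2\beta y\big).$$
We group the terms of $\sum_{x\in\Lambda}w'_x$ according to the pair of adjacent rows that they involve.

Consider two adjacent rows $(a_i)$ and $(b_i)$ of $\Lambda$, with $a_0=b_0=-1$ and $a_{l+1}=b_{l+1}=1$. They contribute $s(F_l-F_0)$, where
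$$F_i=(a_ia_{i+1}+b_ib_{i+1})\cosh2\beta-s\,(a_ib_{i+1}+a_{i+1}b_i).$$
This contribution equals $se^{-2\beta}(a_1+b_1+a_l+b_l)$.

Consider next the bottom or top row $(a_i)$, together with the adjacent boundary values $h_1\le\dots\le h_l$. Put $c_i=\cosh2\beta h_i$ and $s_i=\sinh2\beta h_i$. Summation by parts shows that the contribution $s\sum_i(a_{i+1}-a_{i-1})(c_ia_i-s_i)$ equals, up to a constant,
$$s\Big\{e^{2\beta h_1}a_1+e^{-2\beta h_l}a_l+\sum_{i<l}\big[(s_{i+1}-s_i)(a_i+a_{i+1})-(c_{i+1}-c_i)a_ia_{i+1}\big]\Big\}.$$
Each square bracket is an increasing function, because $|c_{i+1}-c_i|\le s_{i+1}-s_i$. If $h_i=-1$ and $h_{i+1}\ge0$, the bracket is still increasing after $(1-e^{-2\beta})a_i$ is subtracted.

*Step 3: pinned sites.* If $x$ is pinned at $+1$ and is not irregular, then
$$-w'_x=-s(1-W)\big(e^{-2\beta N}+e^{-2\beta S}\big).$$
If $x$ is pinned at $-1$ and is not irregular, then
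$$-w'_x=s(1+E)\big(e^{2\beta N}+e^{2\beta S}\big).$$
These functions are increasing. They remain so after subtracting $2se^{-2\beta}W$ and $2se^{-2\beta}E$ respectively.

*Step 4.* Write
$$\sum_{x\text{ unpinned}}w_x=\sum_{x\in\Lambda}w'_x-\sum_{x\text{ pinned}}w'_x+\sum_{x\text{ unpinned}}(w_x-w'_x).$$
A term of the last sum vanishes unless $x$ is irregular. By Steps 2 and 3, the right side is the sum of three parts:

* an increasing function;
* $c\sum\sigma_x$, summed over the exposed sites outside $X$;
* one bounded term for each irregular site, depending only on that site and its neighbours.

The lemma follows from (3.1), the FKG inequality and (2.3). ∎

### 3.2 Proof of Lemma 2.3

Let $\pi^0$ be obtained from $\pi$ by releasing the pins equal to $-1$ and replacing the boundary values $-1$ by $0$. The first term of (2.5) is at most $\pi^0(\sigma_x\mid+\text{ outside }B(x))$.

Given $\mathcal M$, all sites adjacent to $\mathcal M$ or to a fixed $-1$ are plus, unless they belong to $\mathcal M$. So the spins outside $\mathcal M$ dominate $\pi^0$, and $\pi(\sigma_x)\ge\pi^0(\sigma_x)-2\pi(x\in\mathcal M)$. It therefore suffices to prove (2.5) for $\pi^0$, with $l^{-10}$ on the right.

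Use the FK representation of $\pi^0$, in which the fixed sites are wired to a ghost. Let $m=\lfloor r/20\rfloor$. Consider all $m\times3m$ rectangles, in both orientations, that lie in $\Lambda$ or have a short side on the plus segment. By (D) and monotonicity, for large $K$ they are all crossed lengthwise with probability at least $1-l^{-10}$.

On that event the crossings form one network, which is connected to the ghost. Moreover, $B(x)$ contains an open circuit, or an open arc ending at the sides of $\Lambda$, that separates $x$ from $\Lambda\setminus B(x)$. The outermost such path meets the network, so it is connected to the ghost.

Condition on this outermost path, on the edges outside it, and on its being connected to the ghost. The law inside is the FK measure with the path wired to the ghost, conditioned on an increasing event. Under this law $x$ is connected to the ghost with probability at least $\pi^0(\sigma_x\mid+\text{ outside }B(x))$. This proves (2.5).

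For (2.6), let $\pi_B$ denote conditional expectation given the spins outside $B(x)$. Then
$$\mathrm{Cov}_\pi(g,\sigma_x)=\pi\big((g-\pi_Bg)\,\sigma_x\big)+\mathrm{Cov}_\pi(g,\pi_B\sigma_x).$$
Bound the first term by (2.4). The second is at most $\pi(|\pi_B\sigma_x-\pi(\sigma_x)|)$, which is at most $2\varepsilon_x$ by (2.5). ∎

### 3.3 Proof of Lemma 2.4

In this subsection the exponents of $l$ do not depend on $K$.

*Step 1: lower bounds.* With all weights equal to $e^{-2\beta}$ and $k\le l$, we claim that
$$\langle(0,0),(0,k)\rangle_{[0,l]\times[0,k]}\ge l^{-C}e^{-\tau k},\qquad\langle(0,k),(k,0)\rangle_{[0,k]^2}\ge l^{-C}e^{-2\theta k}.\tag{3.2}$$
Let $m=\lceil2\theta^{-1}\log l\rceil$. If $k\le2m$, a single path gives (3.2). Otherwise move both points inwards by $m$, along the left side in the first case and along the diagonal in the second.

For the new points, use the lower bound in (A), in the half-plane or in the plane respectively. By (C) and (A), the open contours that leave the rectangle carry a fraction at most $Cl^{5/2}e^{-2\theta m}=o(1)$ of the weight. By (C) with one arc, the two-point function of the new points in the rectangle is thus at least a constant times that lower bound. Returning to the corners costs a factor $e^{-Cm}$, by Griffiths' inequality.

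*Step 2: upper bound with weak walls.* Consider a dual square of side at most $l$ whose boundary edges have weight at most $e^{-2\beta\delta}$. Fix a small $\epsilon>0$. Assign a cost to each segment as follows. A segment lying in a side costs $\tau_\delta-\epsilon$ times its length. Any other segment $z$ costs $\max\{\tau\|z\|_\infty,\theta\|z\|_1\}$. Let $d(u,v)$ be the least cost of a polygonal path from $u$ to $v$ in the square. We claim that
$$\langle u,v\rangle\le C_\epsilon\,l^8e^{-d(u,v)}.\tag{3.3}$$

We first prove a crude bound. Let $R$ be a large constant, and reset to $e^{-2\beta}$ the weights within distance $3R$ of the corners. This changes two-point functions by a bounded factor. Each box of radius $R$ now sees modified edges on at most one side.

Inside such a box, split a contour at its first and last visits to that side. By (A), (B) and (C), the two-point functions from the centre to the points at $\ell^\infty$-distance $R$ sum to at most $CR^3e^{-\tau_\delta R}\le e^{-(\tau_\delta-\epsilon)R}$. Iterating the Simon–Lieb inequality [Li80] gives
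$$\langle u,v\rangle\le C_\epsilon e^{-(\tau_\delta-\epsilon)\|u-v\|_\infty}.$$

Now follow the open contour until it meets a side, then until its last visit to that side, and repeat. This produces at most four arcs with both ends on one side, and at most five arcs that use no boundary edge. Apply (C), with the crude bound for the former and (A) for the latter. Summing over the at most eight intermediate points gives (3.3).

*Step 3: proof of (a).* The open contour starts at $u=(\frac12,k+\frac12)$ and ends at the bottom left corner. By (3.2), the normalizing two-point function is at least $l^{-C}e^{-\tau k}$. The edges of weight $1$ form two boundary arcs: the bottom, and an upper arc beyond the spike. Stop the contour when it first meets one of them.

Case 1: it meets the bottom. The stopped contour separates $\mathcal M$ from the right side. On the event in question it therefore passes through a point $v$ with $v_1\ge r-1$ and $v_2\ge k-1$. Split it at $v$.

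Case 2: it meets the upper arc. The stopped contour has then gone around the spike, so it reaches abscissa $r$. A later arc of the contour goes from the upper arc to the bottom without using an edge of weight $1$.

In both cases there are two disjoint arcs avoiding the edges of weight $1$. The $\ell^\infty$-distances between their endpoints add up to at least $r+k-4$. By (C) and (A), the probability is at most $l^Ce^{-\tau r}$.

*Step 4: proof of (b).* Choose $\epsilon$ so that $\theta'=\tau_\delta-\epsilon>\theta$. Then $d(u,v)\ge\max\{\theta'\|u-v\|_\infty,\theta\|u-v\|_1\}$. Shift coordinates so that the open contour runs from $u=(0,k)$ to $u'=(k,0)$.

On the event in question, and up to symmetry, the contour passes through a point $v$ with $v_1\ge r-3$ and $v_2\ge k-3$. For such $v$,
$$d(u,v)+d(v,u')\ge\theta'v_1+\theta(2k-3-v_1)\ge2\theta k+(\theta'-\theta)r-C.$$
By (C), (3.3) and (3.2), the probability is at most $l^Ce^{-(\theta'-\theta)r}$.

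Both bounds are below $l^{-10}$ once $K$ is large. ∎

## 4 Proof of Theorems 1.1 and 1.2

Fix $K$ so that Lemmas 2.3 and 2.4 hold. We write $a\lesssim b$ for $a\le b+l^C\lambda+Cl^{-7}$. By (2.1), the relation $f(+)\lesssim f(-)$ implies $\lambda\ge l^{-C}$.

### 4.1 The elementary steps

Each state $\pi$ below is upper, or differs from a lower state by $O(r)$ pins and boundary values. In the second case its density with respect to the lower state is at most $e^{Cr}$. So Lemma 2.1 always gives $G_\pi(f)\le l^C\lambda$.

Call a site *screened* if Lemma 2.3 applies to it with $\varepsilon_x\le3l^{-10}$. Suppose that $x$ is screened. Or suppose that $\pi$ is sorted, $x$ is exposed, $|X|\le Cl$ and all sites of $X$ are screened. In either case Lemmas 2.2 and 2.3 give
$$\mathrm{Cov}_\pi(f,\sigma_x)\le l^C\lambda+Cl^{-9}.$$
We then call pinning $x$, or changing a boundary value next to $x$, a *small step*. Any $O(l^2)$ small steps change the mean of $f$ by at most $l^C\lambda+Cl^{-7}$.

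*Finishing in the plus phase.* Let $\omega\ge0$, and let $I$ consist of the lowest $r$ sites of the right side. Suppose that $\omega'\ge0$, that $\omega'=1$ on $I$, and that $\omega'\le\omega$ off $I$. Then
$$f(+)\lesssim\mu^{\omega'}(f).\tag{4.1}$$
Indeed, raise the boundary values off $I$ to those of $\omega$, one at a time, and then pin all sites to $+1$. Since $\mathcal M$ is empty, all these steps are small.

*Lowering the spike.* Suppose that the left boundary value is $-1$ exactly on the rows $1,\dots,k$, and that for $k<l$ the spike in row $k+1$ is present. Pin $(r,k),(r-1,k),\dots,(1,k)$ to $+1$, in this order. Then release the spike in row $k+1$, which can only lower the mean of $f$. The boundary value at $(0,k)$ has become irrelevant, and we may change it.

Each site pinned after the first is exposed. The irregular sites that do not come from the right side are of two kinds: the right ends of the two spikes, and the sites of the left column above row $k+1$. Suppose that $\mathcal M$ contains $(r,k)$, or an unpinned site equal or adjacent to one of these irregular sites. Then $\mathcal M$ contains a site $(i,j)$ with $i\ge r-1$ and $j\ge k-1$, because a minus path can get above the spike only by going around it.

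This event is decreasing, so Lemma 2.4 bounds it also when there are additional plus pins or higher boundary values. The operation therefore consists of small steps whenever Lemma 2.4 applies and the sites of $X$ near the right side are screened.

### 4.2 Proof of Theorem 1.2(a)

Let the plus side be the right one. Let $\mu^{ab}$ denote the Gibbs state with value $a$ on the left, $b$ on the right, and $0$ on the top and bottom. The state $\mu^{-+}$ is lower. The argument for (2.7) applies to it, and gives
$$\mu^{-+}(f)-f(-)\le Cl^3\lambda .$$

For $0\le k<l$, let $\pi_k$ be the state described in Lemma 2.4(a). The state $\pi_{l-1}$ is $\mu^{-+}$ conditioned on an event of probability at least $e^{-Cr}$. Since $f\ge f(-)$ everywhere, $\pi_{l-1}(f)\lesssim f(-)$.

Lowering the spike takes $\pi_k$ to $\pi_{k-1}$. The states involved are sorted, and the right side produces no irregular sites. By Lemma 2.4(a) all pinnings are small steps, so $\pi_0(f)\lesssim f(-)$.

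Finally, $\pi_0$ dominates $\mu^{0+}$. By (4.1),
$$f(+)\lesssim\mu^{0+}(f)\le\pi_0(f)\lesssim f(-).\qquad∎$$

### 4.3 Proof of Theorem 1.1(a)

*Step 1: filling a corner.* Use the boundary values $-1$ on the left and the bottom, and $\delta$ on the top and the right. Start with all sites pinned at $-1$, so that the mean of $f$ is $f(-)$.

Let $Q_k$ be the $k\times k$ square in the upper right corner. We pass from the unpinned set $Q_k$ to $Q_{k+1}$ by releasing one site at a time. First release the column to the left of $Q_k$. Then release the row beneath, from right to left.

Throughout, we keep a *collar*: the right boundary value is $1$ on the lowest $r$ rows that contain unpinned sites, or on all of them if there are fewer. Before a new row is begun, we move the collar down by one site. This can only lower the mean of $f$.

Each released site is exposed in the new state, which is sorted. The only irregular sites are those of the right column above the collar. The present state dominates the one with unpinned set $Q_k$ and no collar. So Lemma 2.4(b), applied to $Q_k$ with $n=k$, shows that the sites of $X$ are screened. Each release is thus the reverse of a small step.

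We arrive at a state $\rho_l$ with no pins and with collar $I$, and $\rho_l(f)\lesssim f(-)$.

*Step 2: emptying the opposite corner.* For $0\le k<l$, define $\rho_k$ as follows. The boundary values are $-1$ on the first $k$ sites of the left side and of the bottom, $1$ on $I$, and $\delta$ elsewhere. The spike in row $k+1$ is present.

To pass from $\rho_k$ to $\rho_{k-1}$, first raise the value at $(k,0)$ to $\delta$. The site $(k,1)$ is exposed; for $k=l$ this is due to the collar. Then lower the spike.

All these states are sorted, and they dominate the state in Lemma 2.4(b) with $n=l$. The two regions in that lemma screen, respectively, the sites needed for lowering the spike and the sites of $X$ near the right side above $I$. So all steps are small, and $\rho_0(f)\lesssim f(-)$.

The state $\rho_0$ dominates $\mu^{\omega'}$, where $\omega'=1$ on $I$ and $\omega'=\delta$ elsewhere. By (4.1), $f(+)\lesssim f(-)$. ∎

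### 4.4 Proof of Theorem 1.1(b)

Now $0<\tau_\delta<\theta$. Let $\mu=\mu^\omega$. Let $Q$ be the concentric square at distance $\alpha l$ from the boundary, where $\alpha$ is small. Let $\Gamma$ be the event that a minus circuit in $\Lambda\setminus Q$, for the triangular adjacency, surrounds $Q$. We use $\Gamma^c$ in (1.1).

*Step 1: the weight of the trap.* By (D), with high probability an FK-open path crosses the annulus $\Lambda\setminus Q$. It is coloured plus with probability at least $\frac12$. So $\mu(\Gamma^c)\ge\frac14$.

Fix $\epsilon>0$. By (B) and Griffiths' inequalities there is a constant $R$ with the following property. Within the strip of width $R$ along a side, the dual two-point function between the two corners is at least $c_\epsilon e^{-(\tau_\delta+\epsilon)l}$.

Apply the FKG inequality to the four corresponding dual FK connections. With probability at least $c_\epsilon e^{-4(\tau_\delta+\epsilon)l}$, a dual circuit within distance $R$ of the boundary surrounds the rest of the square. Given the edges in this frame, (D) provides an open circuit around $Q$ inside it with probability at least $\frac12$. That circuit is not connected to the boundary, so it is minus with probability $\frac12$. Hence
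$$\mu(\Gamma)\ge c_\epsilon e^{-4(\tau_\delta+\epsilon)l}.$$

*Step 2: the boundary of the trap.* Suppose that $\sigma\in\Gamma$ and $\sigma^x\notin\Gamma$. Then plus paths join neighbours of $x$ to $\partial\Lambda$ and to the inner boundary of the annulus. The outer boundary $\gamma$ of the minus cluster of $x$ is a contour that surrounds $Q$ and passes next to $x$. There are two possibilities:

* $x$ is at distance at least $\alpha l/2$ from the boundary;
* the inner plus path is enclosed by a second contour, of diameter at least $\alpha l/2-3$.

Mark on $\gamma$ a point next to $x$. Mark also one point outside $Q$ on each of the four axis-parallel rays from the centre. Join the marked points, in their order along $\gamma$, by paths that realize the cost $d$ of (3.3). This gives a closed polygon of $\ell^1$-length at least $4(1-2\alpha)l-C$. Its cost is at least $\tau_\delta-\epsilon$ times its $\ell^1$-length, plus $\theta-\tau_\delta$ times the $\ell^1$-length that lies off the sides.

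Case 1: the polygon misses a side. The marked point on the ray towards that side is at distance at least $l/2-C$ from the other sides. So at least this much length lies off the sides.

Case 2: the polygon meets all four sides. Its $\ell^1$-length is then at least $4l$. Under the first possibility above, a length at least $\alpha l/2-C$ lies off the sides. Under the second, two distant points of the second contour contribute a further cost $(\tau_\delta-\epsilon)(\alpha l/2-3)$.

Choose $\alpha$ small. In all cases the total cost is then at least $4(\tau_\delta-\epsilon)l+c\alpha l-C$, where $c$ does not depend on $\epsilon$. By (C) and (3.3), the double sum in (1.1) is at most
$$C_\epsilon l^C\exp\big(-4(\tau_\delta-\epsilon)l-c\alpha l\big).$$
Together with Step 1, and with $8\epsilon<c\alpha/2$, this proves the claim. ∎

### 4.5 Proof of Theorem 1.2(b)

Let $\mu=\mu^0$.

*Step 1: upper bound.* Let $\Gamma$ be the event that there is a left–right plus crossing for the triangular adjacency. By symmetry, $\mu(\Gamma)=\frac12$.

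If $x$ is pivotal for $\Gamma$, then four alternating arms join $x$ to the four sides. Between each two consecutive arms, a contour arc runs from near $x$ to one of the two corresponding sides. Let $a,a'$ be the distances from $x$ to the left and right sides, and $b,b'$ those to the bottom and top. Up to a constant, the $\ell^\infty$-distances between the endpoints of the four arcs add up to at least
$$\min(a,b)+\min(a,b')+\min(a',b)+\min(a',b')\ge l-1 .$$
Stop the arcs when they first reach the boundary. By (C) and (A), $\mu(x\text{ is pivotal})\le l^Ce^{-\tau l}$. Now use the upper bound in Theorem 1.4.

*Step 2: removing the boundary layers.* Let $\mathcal F$ be generated by the spins in the columns $r+1,\dots,l-r$, and put $\tilde f=\mu(f\mid\mathcal F)$. This function is increasing. By (2.4) and Lemma 2.1, $\mu(|f-\tilde f|)\le l^C\lambda$. It follows that $G_\mu(\tilde f)\le l^C\lambda$.

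Let $p^+$ and $p^-$ be the densities on $\mathcal F$ of $\mu^{0+}$ and $\mu^{-0}$ with respect to $\mu$. We claim that $p^\pm\le l^C$.

By monotonicity, $p^+$ is largest when all spins in $\mathcal F$ are plus. Let $\mu_j$ have boundary value $1$ on the lowest $j-1$ sites of the right side, and $0$ elsewhere. The maximum of $p^+$ equals
$$\prod_{j=1}^l\frac{\mu_j\big(e^{\beta\sigma_{(l,j)}}\mid+\text{ on }\mathcal F\big)}{\mu_j\big(e^{\beta\sigma_{(l,j)}}\big)}.$$
The first $r$ factors are at most $e^{2\beta}$. By (2.5), the others are at most $1+Cl^{-10}$. This proves the claim for $p^+$, and $p^-$ is symmetric.

*Step 3: lower bound.* Put $m^+=\mu^{0+}(\tilde f)$ and $m^-=\mu^{-0}(\tilde f)$. Let $\omega'$ be the indicator of $I$. Then $\mu^{\omega'}\le l^C\mu$, and $\mu^{0+}$ dominates $\mu^{\omega'}$. So (4.1) gives
$$f(+)\lesssim\mu^{\omega'}(f)\lesssim\mu^{\omega'}(\tilde f)\le m^+ .$$
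Symmetrically, $m^-\lesssim f(-)$. By (2.1), either $\lambda\ge l^{-C}$, and we are done, or $m^+-m^-\ge\frac12$.

By Theorem 1.2(a), the states $\mu^{0+}$ and $\mu^{-0}$ have $\Phi\ge l^{-C}$. So (2.2) and Step 2 yield
$$\mu\big(p^\pm|\tilde f-m^\pm|\big)\le l^CG_\mu(\tilde f)\le l^C\lambda .$$
Since $p^\pm\le l^C$, the triangle inequality gives
$$\tfrac12\,\mu(p^+p^-)\le\mu\big(p^+p^-|\tilde f-m^+|\big)+\mu\big(p^+p^-|\tilde f-m^-|\big)\le l^C\lambda .$$

The left and right boundary layers are independent given $\mathcal F$. Hence
$$\mu(p^+p^-)=\frac{Z^{-+}Z^{00}}{Z^{-0}Z^{0+}}\ \ge\ \frac{Z^{-+}}{Z^{++}}\ \ge\ l^{-C}e^{-\tau l}.$$
The first inequality uses $Z^{-0}=Z^{+0}$ and the FKG inequality $Z^{++}Z^{00}\ge Z^{+0}Z^{0+}$. The second follows from (3.2), because $Z^{-+}/Z^{++}$ is the dual two-point function between the two left corners. Therefore $\lambda\ge l^{-C}e^{-\tau l}$. ∎

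## References

[Ab80] D. B. Abraham, Solvable model with a roughening transition for a planar Ising ferromagnet, *Phys. Rev. Lett.* 44 (1980), 1165–1168.

[AM02] D. B. Abraham and A. Maciołek, Filling transition for a wedge, *Phys. Rev. Lett.* 89 (2002), 286101.

[Al01] K. S. Alexander, The spectral gap of the 2-D stochastic Ising model with nearly single-spin boundary conditions, *J. Stat. Phys.* 104 (2001), 59–87.

[AY01] K. S. Alexander and N. Yoshida, The spectral gap of the 2-D stochastic Ising model with mixed boundary conditions, *J. Stat. Phys.* 104 (2001), 89–109; arXiv:math/0008201.

[CGMS96] F. Cesi, G. Guadagni, F. Martinelli and R. H. Schonmann, On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point, *J. Stat. Phys.* 85 (1996), 55–102.

[CM04] O. Couronné and R. J. Messikh, Surface order large deviations for 2D FK-percolation and Potts models, *Stochastic Process. Appl.* 113 (2004), 81–99.

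[DSS23] J. Ding, J. Song and R. Sun, A new correlation inequality for Ising models with external fields, *Probab. Theory Related Fields* 186 (2023), 477–492.

[GB09] C. Godrèche and A. J. Bray, Nonequilibrium stationary states and phase transitions in directed Ising models, *J. Stat. Mech.* (2009), P12016.

[GG26] S. Ganguly and R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.

[HY97] Y. Higuchi and N. Yoshida, Slow relaxation of 2-D stochastic Ising models with random and non-random boundary conditions, in *New Trends in Stochastic Analysis*, World Scientific, 1997.

[Ku84] H. Künsch, Non reversible stationary measures for infinite interacting particle systems, *Z. Wahrsch. Verw. Gebiete* 66 (1984), 407–424.

[Li80] E. H. Lieb, A refinement of Simon's correlation inequality, *Comm. Math. Phys.* 77 (1980), 127–135.

[LMST13] E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality, *J. Eur. Math. Soc.* 15 (2013), 339–386.

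[LS88] G. F. Lawler and A. D. Sokal, Bounds on the $L^2$ spectrum for Markov chains and Markov processes, *Trans. Amer. Math. Soc.* 309 (1988), 557–580.

[LS12] E. Lubetzky and A. Sly, Critical Ising on the square lattice mixes in polynomial time, *Comm. Math. Phys.* 313 (2012), 815–836.

[Mar94] F. Martinelli, On the two-dimensional dynamical Ising model in the phase coexistence region, *J. Stat. Phys.* 76 (1994), 1179–1246.

[MT10] F. Martinelli and F. L. Toninelli, On the mixing time of the 2D stochastic Ising model with "plus" boundary conditions at low temperature, *Comm. Math. Phys.* 296 (2010), 175–213.

[MW73] B. M. McCoy and T. T. Wu, *The Two-Dimensional Ising Model*, Harvard University Press, 1973.

[Na03] Ş. Nacu, Glauber dynamics on the cycle is monotone, *Probab. Theory Related Fields* 127 (2003), 177–185.

[PV99] C.-E. Pfister and Y. Velenik, Interface, surface tension and reentrant pinning transition in the 2D Ising model, *Comm. Math. Phys.* 204 (1999), 269–312.

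[PW13] Y. Peres and P. Winkler, Can extra updates delay mixing?, *Comm. Math. Phys.* 323 (2013), 1007–1016.

[Tho89] L. E. Thomas, Bound on the mass gap for finite volume stochastic Ising models at low temperature, *Comm. Math. Phys.* 126 (1989), 1–11.
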